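# Periodic subgroups of division rings: a negative solution of the Burnside–Schur problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over a field, every finitely generated periodic group of matrices is finite. We show that this fails over division rings, in every characteristic and already for 1×1 matrices. There is a division ring of characteristic ℓ containing an infinite finitely generated multiplicative p-group if and only if p ∉ {2, ℓ}. In characteristic zero, every infinite finitely generated periodic group without involutions is a quotient of a finitely generated periodic subgroup of a division ring.

## 1. Introduction

The central question of simultaneous triangularization is when a condition on individual operators controls the group or algebra they generate. Mesyan [Me] treats single operators and finite commuting families in arbitrary dimension. For noncommuting families in finite dimension, the basic answers are three theorems.

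- **Levitzki:** a semigroup of nilpotent matrices is triangularizable.
- **Kolchin:** a group of unipotent matrices is triangularizable.
- **Burnside–Schur:** a finitely generated periodic group of matrices is finite.

Golod's examples [Go] rule out unrestricted infinite-dimensional versions. The classical intermediate setting is a space that may be infinite-dimensional over the ground field but is finite-dimensional over a division ring D commuting with the operators. There Levitzki's theorem still holds, and Kolchin's holds in characteristic zero or large characteristic [Mo]. The third statement becomes the *General Burnside Problem for skew linear groups* (see [SW, CH]):

> Is every finitely generated periodic subgroup of GLₙ(D) finite?

### Previous results

To my knowledge this was open even for n = 1. The answer is positive in the following cases:

- over PI-algebras, by Procesi and Tokarenko (see [CH]);
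- for subnormal subgroups of D^×, by Herstein [He];
- for ascendant subgroups of D^×, and over weakly locally finite division rings, by Chua and Hai [CH].

In the negative direction, Lichtman [Li] showed that the Tits alternative fails in division rings. A recent preprint [OA] gives a counterexample to Kurosh's problem for division rings in characteristic zero. That problem concerns algebraic elements, not elements of finite order, and we do not use its solution.

### Results

For a set π of primes, a *π-number* is a positive integer whose prime factors lie in π. A *π-group* is a group whose element orders are π-numbers. Write μ_q(k) for the group of all roots of unity of q-power order in a field k.

**Theorem A.** *Let π be a nonempty set of odd primes, and let k be a field such that μ_q(k) is finite and nontrivial for each q ∈ π. Let P be an infinite m-generated π-group. Then there are a division k-algebra D and an m-generated π-subgroup of D^× that maps onto P. All elements of prime order in this subgroup lie in k.*

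The hypothesis holds for k = ℚ(ζ_q : q ∈ π), where π may be the set of all odd primes. It also holds for k = 𝔽_ℓ(ζ_q : q ∈ π) when π is finite and ℓ ∉ π.

**Corollary B.** *Let p be a prime and let ℓ be zero or a prime. There is a division ring of characteristic ℓ whose multiplicative group contains an infinite finitely generated p-group if and only if p ∉ {2, ℓ}. Two generators suffice. For p > 665 the group can be chosen nonamenable.*

**Corollary C.** *Let G ≤ D^× be given by Theorem A with π = {p}, and let it act on k̄ ⊗_k D. Every element of G is diagonalizable, but no finite-index subgroup of G has a nonzero finite-dimensional subquotient. In particular, no finite-index subgroup is triangularizable, either in the well-ordered sense or in the chain sense of [Me].*

The construction gives no bound on the exponent. It does not settle the bounded-exponent problem, or Kolchin's problem in small characteristic.

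### Method

We successively impose relations w^N = ζ, where ζ is a central root of unity, so that all elements of prime order are central. Central extensions of this type go back to Adian [Ad1]. They make the twisted group algebra of every finite subgroup a field.

Section 2 turns this local property into maps to division rings, provided the group is virtually compact special. It follows the strategy of Linnell–Schick [LS] and Schreve [Sc], which Fisher and Sánchez-Peralta [FS] used for torsion-free groups.

The main difficulty is to keep the groups virtually compact special. Wise's malnormal special quotient theorem [Wi2] does this when N is divisible by a certain integer, but it gives no control of that integer's prime factors. We need N odd and prime to the characteristic. Theorem 3.3 supplies this control. Its walls are a mod p variant of Wise's antipodal walls [Wi1], and are also related to Osajda's homology covers [Os].

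**From now on π and k are as in Theorem A, and p ∈ π is fixed.** For finite σ ⊆ π, let Z_σ be the cyclic group ∏_{q∈σ} μ_q(k) ≤ k^×.

## 2. Maps to division rings

A *compact special group* is the fundamental group of a compact special cube complex. Such groups are torsion-free and residually finite, and their finite-index subgroups are compact special. We use the following results.

- **Agol [Ag].** A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually compact special.
- **Schreve [Sc, §§2, 6].** Every homomorphism from a compact special group to a finite group factors through a torsion-free elementary amenable group. Every virtually compact special group is *good*: its cohomology with finite coefficients is the direct limit of the cohomology of its finite quotients.
- **Quillen [Qu, §14].** In a group of finite virtual cohomological dimension, a mod q cohomology class that vanishes on all elementary abelian q-subgroups is nilpotent.
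- **Moody [Md].** If E is a division ring and Γ is finitely generated and virtually abelian, then the Grothendieck group G₀(E∗Γ) of a crossed product is generated by modules induced from finite subgroups.

The next lemma is essentially due to Kropholler, Linnell and Moody [KLM].

**Lemma 2.1.** *Let E∗Γ be a crossed product of a division ring and an elementary amenable group. If E∗B is a domain for every finite B ≤ Γ, then E∗Γ is an Ore domain.*

*Proof.* First suppose that Γ has a normal subgroup Λ ≅ ℤ^d of finite index. Then R = E∗Γ is Noetherian. Let E′ be the division ring of fractions of E∗Λ. The function

ρ(M) = dim_{E′}(M ⊗_{E∗Λ} E′) / [Γ : Λ]

is additive on finitely generated right R-modules, and ρ(R) = 1. Each E∗B is a division ring, so modules induced from it are free. By Moody's theorem, ρ is integer-valued.

A nonzero right ideal is torsion-free over E∗Λ, so it has ρ = 1. For x ≠ 0, the kernel of R → xR therefore has ρ = 0, and is zero. Thus R is a Noetherian domain, hence an Ore domain.

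In general, use the hierarchy of [KLM, §3]. It builds elementary amenable groups by directed unions and by extensions with finitely generated virtually abelian quotient. Its stages, from the virtually abelian one onward, are closed under subgroups and finite extensions.

Directed unions preserve the conclusion. Suppose that Γ/Δ is finitely generated virtually abelian and that the lemma holds for finite extensions of Δ. Let E′ now be the division ring of fractions of E∗Δ. Localizing E∗Γ gives E′∗(Γ/Δ). Its subrings corresponding to finite subgroups are localizations of domains. By the first case it is an Ore domain, and hence so is E∗Γ. ∎

**Proposition 2.2.** *Let 1 → Z → Ĝ → G → 1 be a central extension with Z = Z_σ and G virtually compact special. Suppose that every element of prime order in Ĝ lies in Z. Then for every finite set Σ ⊂ Ĝ∖{1} there are a division k-algebra D and a homomorphism Ĝ → D^× that is the identity on Z and kills no element of Σ.*

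*Proof.* Since G is good, the extension splits over a finite-index subgroup. So Ĝ has a compact special normal subgroup H of finite index, which we may choose disjoint from Σ. In particular Ĝ is good. Put Q = Ĝ/HZ.

**Step 1.** *There is a finite-index normal subgroup H₁ of Ĝ, contained in H, such that every element of prime order in Ĝ/H₁ has trivial image in Q.*

Let q be a prime dividing |Q|. On a subgroup of order q, the regular representation of Q has total Chern class (1 − t^{q−1})^{|Q|/q} modulo q. Here t is a non-nilpotent class of degree 2. Hence one Chern class c ∈ H^{>0}(Q; 𝔽_q) is non-nilpotent on every subgroup of order q.

All elementary abelian q-subgroups of Ĝ lie in Z, so the pullback of c vanishes on them. By Quillen's theorem, some power cⁿ vanishes on Ĝ. By goodness, it vanishes on a finite quotient Ĝ/H₁ with H₁ ≤ H. No subgroup of order q in this quotient can inject into Q. Choose H₁ deep enough for all q dividing |Q|.

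**Step 2.** By Schreve's theorem there is U ⊲ H with U ≤ H₁ and H/U torsion-free elementary amenable. Intersecting its finitely many conjugates, we may assume U ⊲ Ĝ. The group Γ = Ĝ/U is elementary amenable and contains Z, and no element of Σ dies in it. By Step 1, every element of prime order in Γ lies in HZ/U ≅ (H/U) × Z, and hence in Z.

**Step 3.** *Every finite subgroup B of Γ containing Z is cyclic.*

The prime divisors of |B| lie in σ, so they are odd. A Sylow q-subgroup has a unique subgroup of order q, so it is cyclic. That subgroup of order q is central. An automorphism of a cyclic q-group that has order prime to q and fixes its elements of order q is trivial. So each Sylow subgroup is central in its normalizer. By Burnside's transfer theorem, B has a normal q-complement for every q. Thus B is nilpotent, and therefore cyclic.

**Step 4.** The ring R = k ⊗_{kZ} kΓ is a crossed product k∗(Γ/Z), and Γ embeds in R^×. By Step 3, a finite subgroup B/Z of order n gives the subring

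k[x]/(xⁿ − ζ), where ζ generates Z.

The integer n is odd. For each prime q dividing n, the element ζ is not a q-th power in k, because its q-part generates the nontrivial group μ_q(k). So xⁿ − ζ is irreducible and the subring is a field. By Lemma 2.1, R has a division ring of fractions D. ∎

## 3. Walls and admissible presentations

Let G be a hyperbolic group with a finite generating family S. Its Cayley graph has one oriented edge for each pair (g, s), so G acts freely on edges. For a set W of edges, we write x ∈ W if the vertex x is an endpoint of one of them.

**Definition.** A *wall system* is a G-invariant partition of the edges into sets, called *walls*, each consisting of edges with a single label, such that the following hold.

- **(W1)** Each wall is quasiconvex.
- **(W2)** For each wall W, the signed number of edges of W on a path from x to y, taken modulo p, depends only on x and y. We denote it by c_W(x,y).
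- **(W3)** The number ν(x,y) of walls with c_W(x,y) ≠ 0 tends to infinity with d(x,y).
- **(W4)** If r ∉ π is prime and g^r W = W, then gW = W.

There are finitely many orbits of walls, and the stabilizer of a wall is transitive on its edges. By (W4), every finite ⟨g⟩-orbit of walls has π-number size. In a free group with its basis, the single edges form a wall system.

**Lemma 3.1.** *A hyperbolic group with a wall system is virtually compact special.*

*Proof.* For each wall W and each a ∈ 𝔽_p, partition G into {x : c_W(1,x) = a} and its complement. Discard the trivial partitions. The resulting family is G-invariant and has finitely many orbits.

The edge boundary of such a partition lies in W. Its stabilizer has finite index in the stabilizer of W, so it is quasiconvex and acts cocompactly on this boundary. The number of partitions separating x from y lies between ν(x,y) and 2ν(x,y).

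Quasiconvexity implies that G acts cocompactly on Sageev's dual CAT(0) cube complex ([Sa], [HW, §7]). The action is proper by (W3). Now apply Agol's theorem. ∎

Consider a finite presentation

G = ⟨S | w₁^{N₁}, …, w_i^{N_i}⟩

in which each N_j > 1 is a π-number and w_j has order exactly N_j. Form a 2-complex X from the Cayley graph as follows. For each j and each coset g⟨w_j⟩, attach one disc along the loop at g labelled w_j^{N_j}.

Call the presentation *admissible* if G is hyperbolic, G has a wall system, and X is contractible. The presentation of a free group with no relators is admissible.

**Lemma 3.2.** *For an admissible presentation:*

1. *every element of prime order is conjugate into some ⟨w_j⟩, so all finite element orders are π-numbers;*
2. *every infinite virtually cyclic subgroup is cyclic.*

*Proof.* The action on X is free away from the centres of the discs, whose stabilizers are the conjugates of the ⟨w_j⟩. By Smith theory, an element of prime order has a nonempty connected fixed set. This set must be a single centre. This proves (1), and shows that such an element has finite centralizer.

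There are no involutions, so an infinite virtually cyclic subgroup maps onto ℤ with finite kernel. Elements of the kernel have infinite centralizers, so the kernel is trivial. ∎

**Theorem 3.3.** *Let G be a non-elementary group with an admissible presentation, and let ⟨w⟩ be a maximal infinite cyclic subgroup. There is a π-number J₀ with the following property. If J is a sufficiently large π-number divisible by J₀, and N = pJ, then adding the relator w^N gives an admissible presentation.*

## 4. Proof of Theorem 3.3

Put K = ⟨⟨w^N⟩⟩ and Ḡ = G/K. In this section, C and O(1) denote bounds **independent of J**. They may depend on G, S, w, p and the given wall system. We enlarge C finitely many times, and take J large compared with all these bounds.

### 4.1 Axes and standard facts

By Lemma 3.2, ⟨w⟩ is a maximal virtually cyclic subgroup. An *axis* is a coset Y = g⟨w⟩. Its stabilizer is generated by w_Y = gwg⁻¹. We measure positions and diameters in Y in powers of w_Y.

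Choose nearest-point projections pr_Y : G → Y equivariantly, and define the integer a_Y(x,y) by

pr_Y(y) = w_Y^{a_Y(x,y)} pr_Y(x).

Thus a_Y(x,z) = a_Y(x,y) + a_Y(y,z). Let τ > 0 be the stable length of w. We use these standard facts of hyperbolic geometry.

- **(G1)** Projections are coarsely Lipschitz. Distinct axes have projections of diameter O(1) to each other. If z lies on a geodesic [x,y], then pr_Y(z) lies between pr_Y(x) and pr_Y(y), up to O(1).
- **(G2)** We have d(x,y) ≤ d(x,Y) + τ|a_Y(x,y)| + d(y,Y) + O(1). If |a_Y(x,y)| > C, then equality holds up to O(1), and [x,y] stays O(1)-close to the path that runs from x to pr_Y(x), along Y to pr_Y(y), and on to y.

An immediate consequence of (G2) is:

- **(G3)** If M ≥ C and |a_Y(x,y)| > M/2 + C, then d(x, w_Y^{±M}y) < d(x,y) for one choice of sign.

For all large N, the following facts are known.

- **(F1)** Ḡ is hyperbolic, and w has order N in it [Ol].
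- **(F2)** K is free with basis {t w^N t⁻¹}, where t runs over a suitable transversal of G/K⟨w⟩. This is the Cohen–Lyndon property [Su].
- **(F3)** For x ∈ G and 1 ≠ κ ∈ K, some axis Y satisfies |a_Y(x,κx)| ≥ 0.95N.

Fact (F3) follows from (G1) and Ol'shanskii's Greendlinger lemma [Ol, Lemmas 4.1 and 6.6]. For fixed ε > 0 and large N, that lemma gives a subsegment of [x,κx] following at least (1−ε)N periods of an axis, at a distance independent of N.

**Contractibility.** The torsion-free group K acts freely on X, so X/K is a classifying space for the free group K. The complex of the new presentation is obtained from X/K by attaching discs indexed by G/K⟨w⟩. By (F2), their boundaries represent conjugates of a free basis. The result is simply connected and acyclic, hence contractible.

The proof of Lemma 3.2(1) now shows that all finite element orders in Ḡ are π-numbers. It remains to construct a wall system for Ḡ.

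### 4.2 Walls and axes

Call a wall W *parallel* to Y if a nontrivial power of w_Y stabilizes W.

If pr_Y(W) has large diameter, quasiconvexity shows that many translates w_Y^j W meet one ball of radius O(1). Two of them must then coincide. So **a wall not parallel to Y has projection of diameter O(1)**.

A parallel wall passes within O(1) of every point of Y, so only finitely many walls are parallel to Y. By (W4), there is a π-number J₀ such that w_Y^{J₀} stabilizes all of them. The same J₀ works for every axis, and it is the J₀ of the theorem.

Let λ_Y be the line through Y labelled …www…. A wall W not parallel to Y meets λ_Y in finitely many edges. Let φ(W,Y) ∈ 𝔽_p be their signed count. We say that W *crosses* Y if it is not parallel to Y and φ(W,Y) ≠ 0.

Suppose that W is not parallel to Y, and that pr_Y(x) and pr_Y(y) are farther than C from pr_Y(W). Computing along the path described in (G2) gives

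(1)  c_W(x,y) = ±φ(W,Y) if pr_Y(W) lies between pr_Y(x) and pr_Y(y), and c_W(x,y) = 0 otherwise.

The sign depends only on the order of pr_Y(x) and pr_Y(y).

*Some wall crosses Y.* To see this, take x, y ∈ Y far apart. Every wall with c_W(x,y) ≠ 0 meets λ_Y. Only O(1) of these are parallel to Y or project within C of x or y. By (W3) there is another one, and by (1) it crosses Y.

### 4.3 Clusters

Generate an equivalence relation on walls by declaring

W ∼ w_Y^J W whenever W crosses Y.

A *cluster* is the union of the walls in an equivalence class. The clusters form a G-invariant partition of the edges. **The walls of Ḡ will be the images of the clusters.** These images form a Ḡ-invariant partition into sets with a single label. Two clusters have the same image exactly when they differ by an element of K.

Any two walls in a cluster are joined by a *chain*

W₀, Y₁, W₁, …, Y_n, W_n  (n ≥ 0),

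where W_{i−1} crosses Y_i, W_i = w_{Y_i}^{e_i J} W_{i−1} with e_i ≠ 0, and Y_i ≠ Y_{i+1}. Note that W_i also crosses Y_i.

**Lemma 4.1.** *For such a chain, let x ∈ W₀ and y ∈ W_n.*

1. *The projections of x and y to Y_i lie within O(1) of the projections of W_{i−1} and W_i, respectively. In particular, |a_{Y_i}(x,y)| ≥ J − O(1).*
2. *A geodesic [x,y] lies within O(1) of the union of the W_i and the Y_i.*
3. *If |a_Y(x,y)| > C, then Y is one of the Y_i, or some W_i is parallel to Y.*

*Proof.* Choose x_i ∈ Y_i within O(1) of W_{i−1}, and put y_i = w_{Y_i}^{e_i J} x_i. Consider the broken geodesic with corners

x, x₁, y₁, x₂, …, x_n, y_n, y.

Its *axial sides* [x_i,y_i] follow Y_i and have length at least τJ − O(1). Its other sides, the *connecting sides*, lie within O(1) of the walls W_i. A connecting side has bounded projection to the adjacent axes, since its wall is not parallel to them. So the Gromov products at all corners are O(1).

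Fix a constant R much larger than these products and the hyperbolicity constant. Remove each connecting side of length at most R by deleting one of its endpoints. Since Y_i ≠ Y_{i+1}, the new corners between axial sides have Gromov products O(R). For large J, the products at the ends of the remaining connecting sides stay bounded independently of R.

Every side is now longer than the sum of the Gromov products at its ends, by a large multiple of the hyperbolicity constant. By the local-to-global principle, [x,y] follows the broken geodesic, in order, at distance O(1). This proves (2).

A side with bounded projection to an axis Y can follow Y only for length O(1). The connecting sides next to [x_i,y_i], and the axial sides just beyond them, have bounded projection to Y_i. So [x,y] begins following Y_i within O(1) of x_i and stops within O(1) of y_i. With (G2), this gives (1).

Finally, suppose that Y is no Y_i and that no W_i is parallel to Y. Then every side has bounded projection to Y. A part of the broken geodesic following Y contains no complete axial side. It therefore meets at most three sides and has length O(1). With (G2), this gives (3). ∎

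We record three consequences.

First, each cluster 𝒲 is quasiconvex, with a constant depending on J. This follows from Lemma 4.1(2), since each Y_i lies within O(J) of 𝒲.

Second, Lemma 4.1(3) and J₀ | J give

(2)  if x, y ∈ 𝒲 and |a_Y(x,y)| > C, then w_Y^J 𝒲 = 𝒲.

Third, 𝒲 has an associated tree 𝒯(𝒲). Its vertices are the walls in 𝒲 and the pairs (Y,Ω), where Ω is a ⟨w_Y^J⟩-orbit of walls in 𝒲 crossing Y. Join W to (Y,Ω) when W ∈ Ω. Paths without backtracking between wall vertices are exactly the chains. A closed chain with n ≥ 1 would contradict Lemma 4.1(1) with x = y. So 𝒯(𝒲) is a tree.

**Lemma 4.2.** *Let x ∈ 𝒲 and y ∈ κ𝒲, where κ ∈ K. If |a_Y(x,y)| ≤ 0.9N for every axis Y, then κ𝒲 = 𝒲.*

*Proof.* Among the elements of K giving the cluster κ𝒲, choose κ to minimize d(x′,y), where x′ = κ⁻¹y ∈ 𝒲. Suppose κ ≠ 1. By (F3), some axis has |a_Y(x′,y)| ≥ 0.95N. Then |a_Y(x,x′)| ≥ 0.05N, so w_Y^N stabilizes 𝒲 by (2). By (G3), one of the points w_Y^{±N}x′ is closer to y than x′ is. So one of the elements κw_Y^{∓N} contradicts the choice of κ. ∎

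Call a geodesic in G *reduced* if it is a lift of a geodesic in Ḡ. By (G3), any two of its vertices satisfy |a_Y| ≤ N/2 + C for all Y. Lemma 4.2 therefore gives

(3)  distinct clusters meeting a reduced geodesic have distinct images in Ḡ.

### 4.4 Verification of (W1) and (W2)

A geodesic between two vertices of the image of 𝒲 lifts to a reduced geodesic starting in 𝒲. By (3), it also ends in 𝒲. So (W1) follows from the quasiconvexity of 𝒲.

For (W2), let c be the sum of the c_W over all walls W ⊂ K𝒲. It is K-invariant, so κ ↦ c(x,κx) is a homomorphism K → 𝔽_p independent of x. We must show that this homomorphism is zero. It suffices to compute c(x, w_Y^N x) for each axis Y and some x ∈ Y.

A wall W parallel to Y is stabilized by w_Y^J. Its contribution is p·c_W(x, w_Y^J x) = 0.

If W is not parallel to Y, its ⟨w_Y^N⟩-orbit contributes φ(W,Y) in total. If this is nonzero, the walls

W, w_Y^J W, …, w_Y^{(p−1)J} W

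lie in one cluster and represent p distinct such orbits, all with the same contribution. These contributions sum to zero, which proves (W2).

### 4.5 Verification of (W3)

Let [x,y] be reduced. For a cluster 𝒲, let c_𝒲 be the sum of the c_W over its walls. By (3), we need to estimate the number ν′ of clusters with c_𝒲(x,y) ≠ 0.

Call an axis *long* if |a_Y(x,y)| ≥ J/2. Long axes pass within O(1) of [x,y], so their number h is finite. We prove

(4)  ν′ ≥ ν(x,y) − O(N)·h and ν′ ≥ h.

For fixed N, these inequalities force ν′ → ∞ as ν(x,y) → ∞, which gives (W3).

**First inequality.** Let c_W(x,y) ≠ 0. If W is the only wall of its cluster meeting [x,y], then that cluster is counted by ν′.

Otherwise, take a chain from W to another such wall. By Lemma 4.1(1) and (G1), its first axis Y is long. Moreover, W contains an edge of λ_Y within O(1) of the interval between pr_Y(x) and pr_Y(y). This interval has length at most N/2 + C. So each long axis accounts for at most O(N) such walls W.

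**Second inequality.** Let Y be long. Choose its integer coordinate so that the projections of x and y are 0 and a, in some order. Then

J/2 ≤ a ≤ pJ/2 + C.

Choose an integer t ∈ [J/10, 2J/5] such that every term of t + Jℤ is at least J/10 away from a. This is possible because the excluded values of t lie in an interval of length J/5. Every term is also at least J/10 away from 0. The number s of terms in [0,a] satisfies

1 ≤ s ≤ 1 + (a − J/5)/J ≤ 1 + p/2 < p.

Translating a wall that crosses Y, we obtain a crossing wall V₀ that projects within O(1) of t. Put V_j = w_Y^{jJ}V₀, and let 𝒲_Y be the cluster containing these walls.

We claim that no other wall V of 𝒲_Y meets [x,y]. There is a chain from some V_j to V whose first axis Y′ differs from Y. Prepending V_{j+1}, Y gives another chain, so Lemma 4.1(1) puts pr_Y(V) within O(1) of t + jJ.

Suppose z ∈ V lies on [x,y]. By (G1) and the choice of t, we have t + jJ ∈ [J/10, a − J/10]. By (G2), z is within O(1) of Y, and hence within O(1) of V_j. But Lemma 4.1(1) says that the projections of V_j and z to Y′ are at least J − O(1) apart. This contradiction proves the claim.

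By (1), it follows that

c_{𝒲_Y}(x,y) = ±s·φ(V₀,Y) ≠ 0.

On both sides of any edge that it shares with 𝒲_Y, the geodesic [x,y] follows Y for length at least τJ/10 − O(1). By (G1), this cannot happen for two different axes at the same edge. So the clusters 𝒲_Y are distinct, which proves (4).

### 4.6 Verification of (W4)

Suppose that an element of Ḡ cyclically permutes r of the new walls, where r ∉ π is prime. Among the elements of G inducing this same permutation, choose u to minimize

|u| = min_z d(z,uz).

The image of u has infinite order, because finite orders in Ḡ are π-numbers. So u has infinite order and stabilizes no axis.

Choose z₀ attaining |u|, and let A be the union of the translates u^j[z₀,uz₀]. This is a |u|-local geodesic, and u moves each of its vertices by exactly |u|. It is a quasigeodesic with uniform constants. For large |u| this is the local-to-global principle, and for bounded |u| there are only finitely many cases up to translation.

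Put β_Y = diam pr_Y(A). This is finite because u does not stabilize Y.

**Step 1.** *Let M ∈ {J,N}. If w_Y^M fixes each of the r walls, then β_Y ≤ M/2 + O(1).*

If β_Y is large, A has a subpath following β_Y − O(1) periods of Y. Since Y and uY have bounded overlap, this subpath has length at most |u| + O(1). Its initial vertex z therefore satisfies |a_Y(z,uz)| ≥ β_Y − O(1).

If this exceeded M/2 + C, then (G3) would give |w_Y^{±M}u| < |u|, contrary to the choice of u. This proves Step 1. Since w_Y^N ∈ K, we obtain in particular

(5)  β_Y ≤ N/2 + O(1) for every Y.

**Step 2.** *The element u^r stabilizes a cluster 𝒲 lying over one of the r walls.*

Fix one of these walls. Choose a vertex x in its full preimage, and z ∈ A, with d(x,z) minimal. Let 𝒲 be a cluster over this wall with x ∈ 𝒲. We claim that

(6)  diam pr_Y({x} ∪ A) ≤ 3N/4 + O(1) for every Y.

Choose a coordinate on Y in which pr_Y(A) spans [0,β], where β = β_Y. After reversing the coordinate if necessary, we may assume that pr_Y(x) = −α with α > C, since otherwise (5) suffices. By (G2),

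d(x,z) ≥ d(x,Y) + τα + d(A,Y) − O(1).

There is z′ ∈ A with pr_Y(z′) = β + O(1) and d(z′,Y) ≤ d(A,Y) + O(1). For large β this follows from (G2), and for bounded β we can take a point of A nearest to Y. Let x′ be the translate w_Y^{±N}x that projects to N − α. It lies over the same wall as x, and

d(x′,z′) ≤ d(x,Y) + τ|N − α − β| + d(A,Y) + O(1).

Minimality gives α ≤ |N − α − β| + O(1). By (5), this excludes α + β ≥ N. Hence 2α + β ≤ N + O(1), and adding (5) proves (6).

Since A is u-invariant, (6) also holds with u^j x in place of x. For large j, no axis Y satisfies both

|a_Y(x,z)| > C and |a_Y(u^j x, u^j z)| > C.

Indeed, such an axis would pass within d(x,z) + O(1) of both z and u^j z, contradicting (5). Therefore |a_Y(x,u^j x)| ≤ 0.9N for all Y once j is large.

When r divides j, the cluster u^j𝒲 is a K-translate of 𝒲. Lemma 4.2 gives u^j𝒲 = 𝒲 for all large multiples j of r. Hence u^r𝒲 = 𝒲.

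**Step 3.** *We have β_Y ≤ J/2 + O(1) for every Y.*

Fix Y and a vertex v. As j → ±∞, the segments u^j[v,z₀] move arbitrarily far from Y. So (G1) and (G2) give

(7)  |a_Y(u^{−j}v, u^j v)| = β_Y + O(1) for all sufficiently large j.

Apply this with v in any of the clusters u^i𝒲, and with j a multiple of r. If β_Y exceeds a suitable constant, (2) shows that w_Y^J stabilizes every u^i𝒲. Step 1 then applies with M = J.

**Step 4.** The element u^r acts on the tree 𝒯(𝒲), preserving the two types of vertices. Suppose it translates along a line. Take a wall W and a vertex (Y,Ω) on that line, and let v ∈ W. For large multiples j of r, the chain from u^{−j}W to u^jW passes through Y. Lemma 4.1(1) and (7) give β_Y ≥ J − O(1), contradicting Step 3.

So u^r fixes a vertex of the tree. It stabilizes no axis, since its image in Ḡ has infinite order. It therefore fixes a wall W ⊂ 𝒲. By (W4) for G, we have uW = W, and hence u𝒲 = 𝒲. This contradicts the assumption that u induces an r-cycle.

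Thus (W4) holds, and Theorem 3.3 is proved. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** Let F be free of rank m, fix a surjection F → P, and enumerate F as g₁, g₂, ….

*The periodic quotient.* We construct admissibly presented groups

F = G₀ → G₁ → G₂ → ⋯,

all mapping onto P, such that g_i has finite order in G_i. Each is non-elementary, because P is infinite and periodic.

If g_i has finite order in G_{i−1}, put G_i = G_{i−1}. Otherwise, by Lemma 3.2, g_i lies in a maximal infinite cyclic subgroup ⟨w⟩. Add a relator w^N by Theorem 3.3, choosing N divisible by the order of w in P.

The direct limit G_∞ is a π-group mapping onto P.

*The central extensions.* For each relator w_j^{N_j}, fix a generator z_j of ∏_{q | N_j} μ_q(k). Let σ_i consist of p and the primes dividing the exponents in the presentation of G_i. Put Z_i = Z_{σ_i} and

Ĝ_i = (F × Z_i) / ⟨⟨ w_j^{N_j} z_j⁻¹ : w_j^{N_j} is a relator of G_i ⟩⟩.

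We check that Z_i injects. Let R be the kernel of F → G_i. Its abelianization is the first homology of the Cayley graph of G_i. Since the associated 2-complex is contractible, this group is free abelian on the boundaries of the discs, and F permutes this basis.

There is therefore an F-invariant homomorphism θ : R → Z_i with θ(w_j^{N_j}) = z_j. The normal subgroup defining Ĝ_i is {(ρ, θ(ρ)⁻¹) : ρ ∈ R}, which meets Z_i trivially. So Ĝ_i is a central extension of G_i by Z_i.

Next we check that every element of prime order in Ĝ_i lies in Z_i. By Lemma 3.2, it suffices to consider the preimage of each ⟨w_j⟩. This preimage is the direct product of a cyclic group of order N_j·ord(z_j) and the part of Z_i of order prime to N_j. It is thus cyclic, and every prime dividing its order divides |Z_i|. So its elements of prime order lie in Z_i.

By Lemma 3.1, Proposition 2.2 applies to every Ĝ_i.

*The limit.* The direct limit Ĝ_∞ is a central extension of G_∞ by Z_∞ = ⋃ Z_i. It is a π-group, and its elements of prime order lie in Z_∞.

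Choose increasing finite sets Σ_i ⊂ F × Z_i whose union is F × Z_∞. Proposition 2.2 gives division k-algebras D_i and homomorphisms Ĝ_i → D_i^× that are the identity on Z_i and kill no element of Σ_i that is nontrivial in Ĝ_i.

Let D be a nonprincipal ultraproduct of the D_i. It is a division k-algebra, and these maps define a homomorphism F × Z_∞ → D^×. An element that is trivial in Ĝ_∞ maps to 1 in almost every D_i. An element that is nontrivial in Ĝ_∞ maps to 1 in only finitely many D_i. So Ĝ_∞ embeds in D^×, with Z_∞ mapping identically into k.

The image of F is an m-generated π-subgroup of D^×. It maps onto G_∞, and hence onto P. ∎

**Proof of Corollary B.** Suppose p ∉ {2, ℓ}. Let k be the prime field of characteristic ℓ with a primitive p-th root of unity adjoined. Apply Theorem A to an infinite two-generator p-group [Go]. For p > 665, we may instead take the free Burnside group B(2,p), which is nonamenable [Ad2]. Any group mapping onto it is also nonamenable.

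Conversely, a division ring of characteristic p has no element of multiplicative order p. A division ring has at most one involution, namely −1. By Shunkov's theorem [Sh], a 2-group with a unique involution is locally cyclic or locally generalized quaternion, and so is locally finite. ∎

**Proof of Corollary C.** Each element of G satisfies a polynomial x^{pⁿ} − 1 with distinct roots, so it is diagonalizable over k̄.

Suppose that a finite-index subgroup G₀ acts on a nonzero finite-dimensional subquotient. Every nontrivial element of G₀ has a power that is a scalar different from 1, so this action is faithful. Then G₀ is an infinite finitely generated periodic linear group over a field, contradicting the Burnside–Schur theorem.

Finally, every maximal chain of subspaces has a one-dimensional gap, so G₀ preserves no such chain. ∎
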